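\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\Esc}{\operatorname{Esc}}
\newcommand{\Sk}{\operatorname{Sk}}

\title{Sparse Subgraphs of Vertex Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every graph has a reweighted subgraph with $O(n)$ edges that preserves its edge expansion up to a constant factor. We prove that the analogue for \emph{vertex} expansion is false, even if $\tilde O(n)$ edges are allowed. There are $n$-vertex graphs with vertex expansion at least $2/3$ in which every spanning subgraph with constant vertex expansion has $n^{1+\Omega(1/\log\log n)}$ edges. The same bound holds for every minor that retains a constant fraction of the treewidth.

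On the other hand, any fixed power of $n$ is a sufficient degree. Every sufficiently large graph with constant vertex expansion has a spanning subgraph with maximum degree $n^\epsilon$ and vertex expansion $\Omega(\epsilon)$. We also determine the worst-case loss in vertex expansion for subgraphs with $\tilde O(n)$ edges. It is $\sqrt{\log n}$, up to a factor $O(\log\log n)$.

The degree-$n^\epsilon$ subgraphs come from a rounding procedure that turns a distribution of leaky vertex separators, in which no edge leaks often, into a true vertex separator.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a graph on $n\ge2$ vertices, and let $N(S)$ be the set of vertices outside $S$ that have a neighbor in $S$. The \emph{vertex expansion} of $G$ is
\[
\psi(G)=\min_{1\le|S|\le n/2}\frac{|N(S)|}{|S|}.
\]
For $0<\alpha\le1$ we call $G$ an \emph{$\alpha$-expander} if $\psi(G)\ge\alpha$. Vertex expansion measures resilience to vertex failures at every scale: deleting $f$ vertices from an $\alpha$-expander separates only $O(f/\alpha)$ vertices from the largest component. Since there are expanders of degree 3, one would expect a dense expander to have many redundant edges. This paper concerns the following question.

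\begin{quote}
\emph{Does every vertex expander contain a sparse spanning subgraph that is still a vertex expander?}
\end{quote}

\paragraph{Sparsification of Edge Cuts and Vertex Cuts.}
Edge cuts are well understood. Bencz\'ur and Karger~\cite{BK} showed that $O(n\log n)$ reweighted edges approximate all of them, and Batson, Spielman, and Srivastava~\cite{BSS} reduced this to $O(n)$. Weights do not help with vertex cuts, because a light edge and a heavy edge destroy a separator equally well.

Nagamochi and Ibaraki~\cite{NI} preserve vertex connectivity up to $k$ with $O(kn)$ edges. For an expander the relevant value of $k$ is linear in $n$. Win's theorem~\cite{Win} implies that an $\alpha$-expander has a spanning tree of degree $O(1/\alpha)$, which the algorithm of F\"urer and Raghavachari~\cite{FR} finds. A tree, of course, does not expand. The cut-matching game of Khandekar, Rao, and Vazirani~\cite{KRV}, played with vertex capacities, finds in any $\Omega(1)$-expander a spanning subgraph of polylogarithmic degree, at a polylogarithmic loss in expansion.

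A similar loss occurs for treewidth. Chekuri and Chuzhoy~\cite{CC} proved that a graph of treewidth $k$ has a subcubic topological minor of treewidth $k/\operatorname{polylog}k$, and they raised the question of sparsifiers that lose only a constant factor. These results do not say whether a somewhat larger budget, such as polylogarithmic degree, would remove the loss.

\begin{table}[t]
\centering
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|}
\multicolumn{3}{l}{\sc Spanning Subgraphs That Always Exist}\\
\multicolumn{1}{l}{}&\multicolumn{1}{l}{Sparsity}&\multicolumn{1}{l}{Vertex expansion}\\\hline
Win~\cite{Win} & degree $O(1)$ & connected only\\\hline
Cut-matching~\cite{KRV} & degree $\operatorname{polylog}n$ & $1/\operatorname{polylog}n$\\\hline
Theorem~\ref{thm:linear} (from \cite{ARV,BSS}) & $O(n)$ edges & $\Omega(1/\sqrt{\log n})$\\\hline
{\bf New} (Theorem~\ref{thm:poly}) & degree $n^\epsilon$ & $\Omega(\epsilon)$\\\hline
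\multicolumn{3}{l}{}\\
\multicolumn{3}{l}{\sc Limits in the Worst Case}\\\hline
{\bf New} (Theorem~\ref{thm:lower}) & $\tilde O(n)$ edges & $O(\log\log n/\sqrt{\log n})$\\\cline{2-3}
 & $n^{1+o(1/\log\log n)}$ edges & $o(1)$\\\hline
\end{tabular}
\caption{\label{tab:results}Sparse spanning subgraphs of $n$-vertex graphs with vertex expansion $\Omega(1)$. The notation $\tilde O$ hides factors of $\operatorname{polylog}n$.}
\end{table}

\paragraph{New Results.}
The answer to the question is no if ``sparse'' means near-linear, and yes if it means $n^{1+\epsilon}$ edges.

We exhibit explicit $2/3$-expanders in which every spanning subgraph with at most $\Delta n$ edges has vertex expansion
\begin{equation}\label{eq:tradeoff}
O\left(\sqrt{\frac{\log(\Delta\log n)\,\log\log n}{\log n}}\right).
\end{equation}
Constant expansion therefore requires average degree $n^{\Omega(1/\log\log n)}$. The sparse subgraphs of these graphs have sublinear pathwidth, so it does not help to give up a constant fraction of the vertices, or to pass to a minor. In particular, a treewidth sparsifier that loses only a constant factor may need $k^{1+\Omega(1/\log\log k)}$ edges.

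In the other direction, we prove that for every integer $\ell\ge1$, every $\alpha$-expander has a spanning subgraph with maximum degree $O(\ell^3\alpha^{-4}n^{2/\ell}\log n)$ and vertex expansion $\Omega(\alpha^2/\ell)$. The loss in expansion is independent of $n$.

Finally, a short argument from known tools shows that $O(n)$ edges always suffice for expansion $\Omega(\alpha/\sqrt{\log n})$. Thus (\ref{eq:tradeoff}) is tight up to $O(\log\log n)$ when $\Delta$ is polylogarithmic. Table~\ref{tab:results} collects these bounds. Our upper bounds are existential, and they do not match the lower bound for every $\Delta$. Section~\ref{sect:conclusion} describes the remaining gaps.

\paragraph{Related Work.}
Geometric graphs in high dimension are the standard examples on which vertex and edge expansion differ. The closest to ours are those of Louis, Raghavendra, and Vempala~\cite{LRV} and of Kwok, Lau, and Tung~\cite{KLT}, where vertex expansion depends on the degree $\Delta$ through a factor $\sqrt{\log\Delta}$. We use the same Gaussian phenomenon, applied to all sparse subgraphs of one graph whose size is controlled. Fischer et al.~\cite{FLNRRS} built Ruzsa--Szemer\'edi graphs of degree $n^{\Omega(1/\log\log n)}$ on a high-dimensional grid, and Goel, Kapralov, and Khanna~\cite{GKK} used such graphs to limit the sparsification of matchings. The $\log\log n$ in our exponent has the same origin as theirs. Those bounds concern edges that run directly between two sets, whereas an expanding subgraph may join the sets by longer paths.

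Feige, Hajiaghayi, and Lee~\cite{FHL} round vertex separator relaxations through embeddings into the line. The view of vertex expansion as edge expansion under the best reweighting is developed in~\cite{KLT,LTW}. Theorem~\ref{thm:linear} combines these ideas with~\cite{BSS}, and we claim no new technique for it. The sketches in Section~\ref{sect:poly} are the bottom-$k$ samples of Broder~\cite{Broder} and Cohen~\cite{Cohen}.

\subsection{Organization}
Section~\ref{sect:lower} constructs the expanders that cannot be sparsified. Section~\ref{sect:leaky} shows that a graph either has a good fractional subgraph or has a distribution of leaky separators, and derives the bound for $O(n)$ edges. Section~\ref{sect:poly} gives the rounding procedure and the bound for degree $n^\epsilon$. Section~\ref{sect:conclusion} lists open problems.

\section{Expanders That Cannot Be Sparsified}\label{sect:lower}

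Let $d\ge4$ be even, let $R\ge1$, and put $n=d^d$. The graph $G_{d,R}$ has vertex set $\{1,\ldots,d\}^d$, and distinct vertices $u,v$ are adjacent when $\|u-v\|_2\le Rd$. The case $R=1$ is enough for the claims of the introduction.

\begin{theorem}\label{thm:lower}
The graph $G_{d,R}$ is a $2/3$-expander. Let $\Delta\ge1$, let $H$ be any subgraph of $G_{d,R}$ with at most $\Delta n$ edges, and put
\[
\omega=9R\sqrt{\frac{\ln(\Delta d)}{d}}.
\]
\begin{enumerate}
\item $H$ has a path decomposition whose bags have size at most $\omega n$.
\item If $H$ has $n'\ge2$ vertices then $\psi(H)\le3\omega n/n'$.
\end{enumerate}
\end{theorem}

An edge of $G_{d,1}$ may have length $d$, which is also the order of the standard deviation of the grid in any direction. So every cut is crossed by many edges that point straight through it. Any one edge, however, is nearly perpendicular to all but an exponentially small fraction of the directions. A subgraph of degree $e^{o(d)}$ must therefore neglect some direction.

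\subsection{Expansion}

Let $\Phi$ be the standard normal distribution function. We use the Gaussian isoperimetric inequality, with its usual transfer to the cube.

\begin{theorem}[Borell~\cite{Borell}; Sudakov and Tsirelson~\cite{ST}]\label{thm:gauss}
If a Borel set $W\subset\R^d$ has standard Gaussian measure $\Phi(t)$, then the set of points within Euclidean distance $R$ of some point of $W$ has measure at least $\Phi(t+R)$.
\end{theorem}

\begin{lemma}\label{lem:iso}
If $S$ is a set of $\Phi(t)n$ vertices of $G_{d,R}$, then $|S\cup N(S)|\ge\Phi(t+R)n$. In particular, $\psi(G_{d,R})\ge2/3$.
\end{lemma}

\begin{proof}
Define $\pi:\R^d\to\{1,\ldots,d\}^d$ by $\pi(w)_j=\lceil d\,\Phi(w_j)\rceil$. This map sends Gaussian measure to the uniform measure. Since $\Phi'\le1/\sqrt{2\pi}<0.4$, whenever $\|w-w'\|_2\le R$ we have
\[
\|\pi(w)-\pi(w')\|_2\le0.4Rd+\sqrt d\le Rd.
\]
Thus $\pi$ maps the $R$-neighborhood of $\pi^{-1}(S)$ into $S\cup N(S)$, and Theorem~\ref{thm:gauss} gives the first claim.

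The function $\Phi$ is log-concave, so $\Phi(t+R)/\Phi(t)$ is nonincreasing in $t$. For $t\le0$ this ratio is at least $2\Phi(1)>5/3$, which gives the second claim.
\end{proof}

\subsection{Sparse Subgraphs}

For $\sigma\in\{-1,1\}^d$, define the integer-valued height function $h_\sigma(v)=\sum_j\sigma_jv_j$.

\begin{lemma}\label{lem:level}
For every $\sigma$, each value of $h_\sigma$ is taken by at most $2n/d^{3/2}$ vertices.
\end{lemma}

\begin{proof}
Write a uniformly random vertex as $v_j=r_j+(d/2)b_j$, where the $r_j\in\{1,\ldots,d/2\}$ and $b_j\in\{0,1\}$ are uniform and independent. Condition on $r_2,\ldots,r_d$. Modulo $d/2$, the equation $h_\sigma(v)=c$ determines $r_1$, which takes the required value with probability $2/d$. The equation then prescribes $\sum_j\sigma_jb_j$. This sum is a shifted binomial variable, so it takes any given value with probability at most $\binom{d}{d/2}2^{-d}\le1/\sqrt d$.
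\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The expansion bound is Lemma~\ref{lem:iso}. Put $\lambda=\sqrt{2\ln(2\Delta d)}$, and call an edge $\{u,v\}$ of $H$ \emph{long} if $|h_\sigma(u)-h_\sigma(v)|>\lambda Rd$. For uniformly random $\sigma$, Hoeffding's inequality shows that a given edge is long with probability at most $2e^{-\lambda^2/2}=1/(\Delta d)$. Fix a $\sigma$ with at most $n/d$ long edges, and let $L$ contain one endpoint of each.

For each integer $j$ from $\min h_\sigma$ to $\max h_\sigma$, form the bag
\[
B_j=L\cup\{v\in V(H)\mid j\le h_\sigma(v)\le j+\lambda Rd\}.
\]
Every vertex of $H$ lies in a nonempty interval of bags. A long edge has an endpoint that lies in all bags. Any other edge lies in the bag indexed by the height of its lower endpoint. Hence the bags form a path decomposition. By Lemma~\ref{lem:level},
\[
|B_j|\le\frac nd+(\lambda Rd+1)\frac{2n}{d^{3/2}}\le\frac{5\lambda Rn}{\sqrt d}\le\omega n,
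\]
where the last step uses $\lambda^2\le3\ln(\Delta d)$. This proves Part 1.

For Part 2, sort the vertices of $H$ by the index of their last bag. Let $S$ consist of the first $\lfloor n'/2\rfloor\ge n'/3$ of them, and let $B_j$ be the last bag that meets $S$. A vertex of $N_H(S)$ appears in a bag of index at most $j$ and in a bag of index at least $j$. So $N_H(S)\subseteq B_j$.
\end{proof}

Since $\ln n/\ln\ln n\le d\le\ln n$, Theorem~\ref{thm:lower} with $R=1$ gives (\ref{eq:tradeoff}).

\begin{corollary}\label{cor:lower}
Fix $c>0$, let $G=G_{d,1}$, and let $d\to\infty$.
\begin{enumerate}
\item Every subgraph of $G$ with at least $cn$ vertices and vertex expansion at least $c$ has $n^{1+\Omega(1/\log\log n)}$ edges.
\item The treewidth of $G$ is $k=\Theta(n)$, and every minor of $G$ with treewidth at least $ck$ has $k^{1+\Omega(1/\log\log k)}$ edges.
\end{enumerate}
\end{corollary}

\begin{proof}
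In Part 1, Theorem~\ref{thm:lower} forces $\omega\ge c^2/3$. Hence $\Delta\ge e^{\Omega(d)}/d=n^{\Omega(1/\log\log n)}$.

For Part 2, a tree decomposition of $G$ has a bag $B$ such that every component of $G-B$ has at most $n/2$ vertices. Either $|B|>n/4$, or some union $S$ of these components has $n/4\le|S|\le n/2$, in which case $|B|\ge|N(S)|\ge n/6$. So $k\ge n/6-1$. A minor with at most $\Delta n$ edges is a minor of a subgraph with at most $(\Delta+1)n$ edges, obtained by keeping a spanning tree of each branch set. Its treewidth is at most the pathwidth of that subgraph, and we conclude as in Part 1.
\end{proof}

\begin{remark}
A much stronger expansion hypothesis does not avoid the obstruction. Let $\beta=\Phi(-R/2)\le e^{-R^2/8}$. By Lemma~\ref{lem:iso}, sets of at most $\beta n$ vertices in $G_{d,R}$ expand by a factor of at least $1/\beta-2$, and any two disjoint sets of more than $\beta n$ vertices are joined by an edge. For $R=d^{0.49}$ we have $1/\beta\ge\exp((\log n)^{0.97})$ when $d$ is large. Even so, every subgraph with $\tilde O(n)$ edges has pathwidth $o(n)$.
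\end{remark}

\section{Leaky Separators}\label{sect:leaky}

From now on $G=(V,E)$ is an arbitrary $\alpha$-expander. We write $\delta(S)$ for the set of edges leaving $S$, and $x(F)=\sum_{e\in F}x_e$. Sums over $u,v$ range over all \emph{ordered} pairs of vertices.

\begin{definition}
Let $0<\gamma\le\alpha$. A \emph{$\gamma$-pair} consists of disjoint sets $A,Z\subset V$ with $1\le|A|\le n/2$ and $|Z|<\gamma|A|$. Its set of \emph{escaping edges}, $\Esc(A,Z)$, consists of the edges of $G$ between $A$ and $V-(A\cup Z)$.
\end{definition}

A spanning subgraph is a $\gamma$-expander exactly when it contains an escaping edge of every $\gamma$-pair. The natural obstacle to finding a sparse one is a family of pairs from which no edge escapes often.

\begin{definition}\label{def:leaky}
Consider a random $\gamma$-pair $(A,Z)$, and let $s=\E|A|$. Its distribution is a \emph{$(\gamma,D)$-leaky separator} if there is a function $y:V\to\R_{\ge0}$ with $\sum_vy(v)\le s/D$ and
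\[
\Pr[\{u,v\}\in\Esc(A,Z)]\le y(u)+y(v)\qquad\text{for all }\{u,v\}\in E.
\]
\end{definition}

\subsection{Duality and Sampling}

\begin{lemma}\label{lem:dual}
Let $D\ge1$, and suppose $G$ has no $(\gamma,D)$-leaky separator.
\begin{enumerate}
\item There are weights $x:E\to\R_{\ge0}$ such that $x(\delta(v))\le D$ for every vertex $v$, and $x(\Esc(A,Z))\ge|A|$ for every $\gamma$-pair $(A,Z)$.
\item $G$ contains a spanning $\gamma$-expander with maximum degree at most $30D\ln n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Minimize $\max_vx(\delta(v))$ over $x\ge0$, subject to $x(\Esc(A,Z))\ge|A|$ for all $\gamma$-pairs. This linear program is feasible because $\gamma\le\alpha$. Its dual maximizes $\sum w(A,Z)|A|$ over $w,y\ge0$, subject to $\sum_vy(v)\le1$ and
\[
\sum_{(A,Z)\,:\,\{u,v\}\in\Esc(A,Z)}w(A,Z)\le y(u)+y(v)\qquad\text{for all }\{u,v\}\in E.
\]
If the optimum exceeded $D$, then dividing an optimal $w$ and $y$ by $\sum w(A,Z)$ would give a $(\gamma,D)$-leaky separator. This proves Part 1.

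For Part 2, keep each edge $e$ independently with probability $\min\{1,5x_e\ln n\}$. A $\gamma$-pair with $|A|=j$ loses all its escaping edges with probability at most $n^{-5j}$. There are at most $n^{2j}$ such pairs, since $|Z|<j$. So the sample fails to be a $\gamma$-expander with probability at most $\sum_{j\ge1}n^{-3j}\le1/7$. Each degree has mean at most $5D\ln n$, so by a Chernoff bound it exceeds $30D\ln n$ with probability at most $2^{-30D\ln n}\le n^{-20}$. Some sample therefore has both properties.
\end{proof}

It remains to rule out leaky separators. Given one, define
\[
a(v)=\Pr[v\in A],\qquad z(v)=\Pr[v\in Z],\qquad\sep(u,v)=\Pr\big[|A\cap\{u,v\}|=1\big]\quad(u\ne v),
\]
and $\sep(v,v)=0$. Then $\sep$ is an $\ell_1$ pseudometric, and
\begin{equation}\label{eq:totals}
\sum_va(v)=s,\qquad\sum_vz(v)\le\gamma s,\qquad\sum_{u,v}\sep(u,v)=2\,\E\big[|A|(n-|A|)\big]\ge sn.
\end{equation}
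An edge that leaves $A$ either has an endpoint in $Z$ or escapes. Hence, for every $\{u,v\}\in E$,
\begin{equation}\label{eq:edge}
|a(u)-a(v)|\le\sep(u,v)\le z(u)+z(v)+y(u)+y(v).
\end{equation}

The expansion of $G$ enters through the standard sweep argument for vertex separators; compare~\cite{FHL}.

\begin{lemma}\label{lem:sweep}
Let $g:V\to\R$ and $r:V\to\R_{\ge0}$ satisfy $|g(u)-g(v)|\le r(u)+r(v)$ for every edge $\{u,v\}$. Then
\[
\sum_{u,v}|g(u)-g(v)|\le\frac{6n}{\alpha}\sum_vr(v).
\]
\end{lemma}

\begin{proof}
Let $m$ be a median of $g$, and let $I_v=[g(v)-r(v),g(v)+r(v)]$. The intervals of adjacent vertices intersect. For $t>m$, let $S_t$ be the set of vertices whose intervals lie strictly above $t$. For $t<m$, let it be the set of those whose intervals lie strictly below $t$. In both cases $|S_t|\le n/2$, and $t\in I_v$ for all $v\in N(S_t)$. Thus $\alpha|S_t|\le|\{v\mid t\in I_v\}|$. Integrating over $t$ gives
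\[
\alpha\sum_v\max\{0,\,|g(v)-m|-r(v)\}\le2\sum_vr(v).
\]
So $\sum_v|g(v)-m|\le(3/\alpha)\sum_vr(v)$, and the triangle inequality finishes the proof.
\end{proof}

\subsection{Subgraphs of Linear Size}

\begin{theorem}\label{thm:linear}
Every $\alpha$-expander has a spanning subgraph with $O(n)$ edges and vertex expansion $\Omega(\alpha/\sqrt{\log n})$.
\end{theorem}

We need two known results.

\begin{theorem}[Arora, Rao, and Vazirani~\cite{ARV}; see \cite{FHL} for this form]\label{thm:arv}
There is a constant $c_0\in(0,1]$ such that for every $\ell_1$ pseudometric $\mu$ on $n\ge2$ points, some real function $g$ satisfies $|g(u)-g(v)|\le\mu(u,v)$ for all $u,v$, and
\[
\sum_{u,v}|g(u)-g(v)|\ge\frac{c_0}{\sqrt{\ln n}}\sum_{u,v}\mu(u,v).
\]
\end{theorem}

\begin{theorem}[Batson, Spielman, and Srivastava~\cite{BSS}]\label{thm:bss}
For any $x:E\to\R_{\ge0}$ there is an $x':E\to\R_{\ge0}$, supported on $O(n)$ edges, with $x(\delta(S))\le x'(\delta(S))\le2x(\delta(S))$ for all $S\subset V$.
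\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Put $D=13\sqrt{\ln n}/(c_0\alpha)$ and $\gamma=1/D$. Suppose $G$ has a $(\gamma,D)$-leaky separator. Apply Theorem~\ref{thm:arv} to $\sep$. By (\ref{eq:edge}), the resulting $g$ satisfies the hypothesis of Lemma~\ref{lem:sweep} with $r=z+y$. By (\ref{eq:totals}),
\[
\frac{c_0sn}{\sqrt{\ln n}}\le\frac{6n}{\alpha}\cdot\frac{2s}{D}=\frac{12}{13}\cdot\frac{c_0sn}{\sqrt{\ln n}},
\]
a contradiction.

So the weights $x$ of Lemma~\ref{lem:dual}(1) exist. Apply Theorem~\ref{thm:bss}, and let $H$ be the support of $x'$. If $1\le|A|\le n/2$, then $(A,\emptyset)$ is a $\gamma$-pair, and
\[
|A|\le x'(\delta(A))\le\sum_{v\in N_H(A)}x'(\delta(v))\le2D\,|N_H(A)|.\qedhere
\]
\end{proof}

\section{Constant Expansion with Degree $n^\epsilon$}\label{sect:poly}

\begin{theorem}\label{thm:poly}
For every integer $\ell\ge1$, every $n$-vertex $\alpha$-expander has a spanning subgraph with maximum degree $O(\ell^3\alpha^{-4}n^{2/\ell}\log n)$ and vertex expansion at least $\alpha^2/(60300\,\ell)$.
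\end{theorem}

The proof of Theorem~\ref{thm:linear} treats $z$ and $y$ alike, so it gains nothing when escapes are very rare. Here we treat them differently. Each vertex records a small number $\theta$ of sampled sets that contain it. Two adjacent vertices can disagree about a sample because one of them lies in $Z$, or because their edge escapes. The first cause is charged to a vertex. The second is so unlikely that, by a union bound over the edges, it accounts for fewer than $\ell$ samples on any edge not paid for by $y$. Summing random signs over the recorded samples spreads the vertices out by about $\sqrt\theta$, which dominates $\ell$ when $\theta\gg\ell^2$.

Fix the parameters
\begin{equation}\label{eq:params}
q=\left\lceil\frac{200\ell}{\alpha}\right\rceil,\qquad\theta=q^2,\qquad\rho=\frac{1}{\theta\,(2n)^{2/\ell}},\qquad\gamma=\frac{\alpha}{300q},\qquad D=\frac{300q}{\alpha\rho}.
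\end{equation}
Since $q\le201\ell/\alpha$, we have $\gamma\ge\alpha^2/(60300\,\ell)$ and $D=O(\ell^3\alpha^{-4}n^{2/\ell})$. By Lemma~\ref{lem:dual}(2), it suffices to prove that $G$ has no $(\gamma,D)$-leaky separator. Assume that it has one, and define $s,y,a,z,\sep$ as in Section~\ref{sect:leaky}.

\subsection{The Sketches}

Draw an infinite sequence $(A_1,Z_1),(A_2,Z_2),\ldots$ of independent samples from the leaky separator. For a vertex $v$ with $a(v)>0$, define the following.
\begin{itemize}
\item The \emph{sketch} $\Sk(v)$ is the set of the first $\theta$ indices $i$ with $v\in A_i$. Its largest element is $\tau(v)$.
\item The vector $c_v$ is $a(v)$ times the indicator vector of $\Sk(v)$.
\item The count $\zeta(v)$ is the number of indices $i\le\tau(v)$ with $v\in Z_i$.
\end{itemize}
If $a(v)=0$, put $\Sk(v)=\emptyset$, $c_v=0$, and $\zeta(v)=0$.

When $a(v)>0$, the $\theta$ pairs indexed by $\Sk(v)$ are independent samples of $(A,Z)$ conditioned on $v\in A$. Also, $\zeta(v)$ counts the failures before the $\theta$th success in trials with success probability $a(v)/(a(v)+z(v))$, so its mean is $\theta z(v)/a(v)$. Hence, for every vertex,
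\begin{equation}\label{eq:zeta}
\E[a(v)\zeta(v)]\le\theta z(v).
\end{equation}

For an ordered pair $(u,v)$ of adjacent vertices, let
\[
X(u,v)=\big|\{i\in\Sk(u)\mid v\notin A_i\cup Z_i\}\big|.
\]
Call the pair \emph{quiet} if $a(u)>0$ and $y(u)+y(v)\le\rho\,a(u)$. Let $\mathcal E$ be the event that $X(u,v)<\ell$ for all quiet pairs.

\begin{lemma}\label{lem:quiet}
$\Pr[\mathcal E]\ge3/4$.
\end{lemma}

\begin{proof}
For a quiet pair, $X(u,v)$ is binomial with $\theta$ trials. Its success probability is
\[
\Pr[u\in A,\ v\notin A\cup Z]/a(u)\le(y(u)+y(v))/a(u)\le\rho.
\]
Thus $\Pr[X(u,v)\ge\ell]\le(\theta\rho)^\ell=1/(4n^2)$. There are at most $n^2$ quiet pairs.
\end{proof}

\subsection{Distances Between Sketches}

Lemma~\ref{lem:near} says that adjacent vertices have similar sketches, up to an error that is charged to the two endpoints separately. Lemma~\ref{lem:far} says that typical pairs do not.

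\begin{lemma}\label{lem:near}
Define
\[
r(v)=\theta z(v)+2a(v)\zeta(v)+2\ell a(v)+3\theta y(v)/\rho.
\]
\begin{enumerate}
\item If $\mathcal E$ holds, then $\|c_u-c_v\|_1\le r(u)+r(v)$ for every edge $\{u,v\}$.
\item $\E\sum_vr(v)\le0.03\,\alpha qs$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a(u)=0$ or $a(v)=0$, then $\|c_u-c_v\|_1=\theta|a(u)-a(v)|$, and Part 1 follows from (\ref{eq:edge}) and $\rho\le1$. Otherwise, assume by symmetry that $\tau(u)\le\tau(v)$. Both sketches have size $\theta$, so with $j=|\Sk(u)-\Sk(v)|$,
\begin{equation}\label{eq:norm}
\|c_u-c_v\|_1=\theta\,|a(u)-a(v)|+2j\min\{a(u),a(v)\}.
\end{equation}
An index $i\in\Sk(u)-\Sk(v)$ is at most $\tau(v)$, so $v\notin A_i$. It is counted by $\zeta(v)$ if $v\in Z_i$, and by $X(u,v)$ if not. Therefore
\[
j\min\{a(u),a(v)\}\le a(v)\zeta(v)+a(u)X(u,v).
\]
If $(u,v)$ is quiet, then $a(u)X(u,v)\le\ell a(u)$ by $\mathcal E$. If it is not, then $a(u)X(u,v)\le\theta a(u)\le\theta(y(u)+y(v))/\rho$. Substituting these bounds and (\ref{eq:edge}) into (\ref{eq:norm}) proves Part 1.

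By (\ref{eq:totals}), (\ref{eq:zeta}), and Definition~\ref{def:leaky},
\[
\E\sum_vr(v)\le s\left(3\theta\gamma+2\ell+\frac{3\theta}{\rho D}\right).
\]
By (\ref{eq:params}), each of the three terms in parentheses is at most $\alpha q/100$. This proves Part 2.
\end{proof}

\begin{lemma}\label{lem:far}
Let $Y=\sum_{u,v}\|c_u-c_v\|_1$. Then $\E[Y\cdot\mathbf 1_{\mathcal E}]\ge\theta sn/2$.
\end{lemma}

\begin{proof}
Each index $i\in\Sk(u)$ with $v\notin A_i$ contributes $a(u)$ to $\|c_u-c_v\|_1$. The expected total contribution of these indices is $\theta\Pr[u\in A,\ v\notin A]$. Exchanging $u$ and $v$ gives a disjoint set of indices, so $\E\|c_u-c_v\|_1\ge\theta\sep(u,v)$. By (\ref{eq:totals}), $\E Y\ge\theta sn$.

On the other hand, $\|c_v\|_1=\theta a(v)$, so $Y\le2\theta sn$ always. By Lemma~\ref{lem:quiet}, the outcomes outside $\mathcal E$ contribute at most $\theta sn/2$ to $\E Y$.
\end{proof}

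\subsection{Projecting to the Line}

We use Khintchine's inequality with Szarek's constant~\cite{Szarek}: if $w$ is a real vector and $\sigma$ is a vector of independent uniform signs, then $\E|\langle\sigma,w\rangle|\ge\|w\|_2/\sqrt2$.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Fix an outcome in $\mathcal E$. Choose independent uniform signs $\sigma_i$, and put $g(v)=\langle\sigma,c_v\rangle$. The vector $c_u-c_v$ has at most $2\theta$ nonzero coordinates, so
\[
\E_\sigma|g(u)-g(v)|\ge\frac{\|c_u-c_v\|_2}{\sqrt2}\ge\frac{\|c_u-c_v\|_1}{2q}.
\]
Hence some choice of signs has $\sum_{u,v}|g(u)-g(v)|\ge Y/(2q)$. Every choice has $|g(u)-g(v)|\le\|c_u-c_v\|_1$. By Lemma~\ref{lem:near}(1) we may apply Lemma~\ref{lem:sweep}, which gives
\[
Y\le\frac{12qn}{\alpha}\sum_vr(v).
\]
This holds throughout $\mathcal E$, and $r$ is nonnegative on all outcomes. Taking expectations and using Lemmas~\ref{lem:far} and~\ref{lem:near}(2),
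\[
\frac{\theta sn}{2}\le\E[Y\cdot\mathbf 1_{\mathcal E}]\le\frac{12qn}{\alpha}\cdot0.03\,\alpha qs=0.36\,\theta sn.
\]
This is impossible, since $s\ge1$. So $G$ has no $(\gamma,D)$-leaky separator, and Lemma~\ref{lem:dual}(2) supplies the subgraph.
\end{proof}

\begin{corollary}\label{cor:upper}
Fix $\alpha$ and let $n$ be sufficiently large. For every $\Delta$ with $\log^9n\le\Delta\le n$, every $n$-vertex $\alpha$-expander has a spanning subgraph with maximum degree at most $\Delta$ and vertex expansion $\Omega(\alpha^2\log\Delta/\log n)$. In particular, for fixed $\epsilon\in(0,1]$, degree $n^\epsilon$ suffices for expansion $\Omega(\epsilon\alpha^2)$.
\end{corollary}

\begin{proof}
Take $\ell=\lceil4\ln n/\ln\Delta\rceil$ in Theorem~\ref{thm:poly}. Then $n^{2/\ell}\le\sqrt\Delta$, and the other factors in the degree bound are $O(\log^4n)=o(\sqrt\Delta)$.
\end{proof}

\section{Conclusions}\label{sect:conclusion}

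Vertex expanders cannot in general be sparsified to near-linear size without losing a factor of about $\sqrt{\log n}$ in expansion. With degree $n^\epsilon$ the loss is a constant. We leave three questions unresolved.

\begin{itemize}
\item The degree needed for constant expansion is at least $n^{\Omega(1/\log\log n)}$ and at most $n^\epsilon$. Does degree $n^{o(1)}$ suffice? More generally, the expansion attainable with degree $\Delta$ lies between $\log\Delta/\log n$ and roughly its square root. Which exponent is correct?

\item Can the factor $\alpha^2$ in Theorem~\ref{thm:poly} be replaced by $\alpha$? A related question is whether every graph of treewidth $k$ has a subgraph with degree $k^\epsilon$ and treewidth $\Omega_\epsilon(k)$.

\item The linear program in Lemma~\ref{lem:dual} has exponentially many constraints. Can a subgraph with the guarantees of Theorem~\ref{thm:poly} be found in polynomial time?
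\end{itemize}

\begin{thebibliography}{99}
\small

\bibitem{ARV} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM}, 56(2), 2009.

\bibitem{BSS} J.~Batson, D.~A. Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 41(6), 2012.

\bibitem{BK} A.~A. Bencz\'ur and D.~R. Karger. Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time. In \emph{STOC}, 1996.

\bibitem{Borell} C.~Borell. The Brunn--Minkowski inequality in Gauss space. \emph{Invent. Math.}, 30, 1975.

\bibitem{Broder} A.~Z. Broder. On the resemblance and containment of documents. In \emph{Compression and Complexity of Sequences}, 1997.

\bibitem{CC} C.~Chekuri and J.~Chuzhoy. Degree-3 treewidth sparsifiers. In \emph{SODA}, 2015. arXiv:1410.1016.

\bibitem{Cohen} E.~Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. Syst. Sci.}, 55(3), 1997.

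\bibitem{FHL} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.}, 38(2), 2008.

\bibitem{FLNRRS} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky. Monotonicity testing over general poset domains. In \emph{STOC}, 2002.

\bibitem{FR} M.~F\"urer and B.~Raghavachari. Approximating the minimum-degree Steiner tree to within one of optimal. \emph{J. Algorithms}, 17(3), 1994.

\bibitem{GKK} A.~Goel, M.~Kapralov, and S.~Khanna. On the communication and streaming complexity of maximum bipartite matching. In \emph{SODA}, 2012.

\bibitem{KRV} R.~Khandekar, S.~Rao, and U.~Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM}, 56(4), 2009.

\bibitem{KLT} T.~C. Kwok, L.~C. Lau, and K.~C. Tung. Cheeger inequalities for vertex expansion and reweighted eigenvalues. In \emph{FOCS}, 2022.

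\bibitem{LTW} L.~C. Lau, K.~C. Tung, and R.~Wang. Fast algorithms for directed graph partitioning using flows and reweighted eigenvalues. In \emph{SODA}, 2024.

\bibitem{LRV} A.~Louis, P.~Raghavendra, and S.~Vempala. The complexity of approximating vertex expansion. In \emph{FOCS}, 2013.

\bibitem{NI} H.~Nagamochi and T.~Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. \emph{Algorithmica}, 7, 1992.

\bibitem{ST} V.~N. Sudakov and B.~S. Tsirelson. Extremal properties of half-spaces for spherically invariant measures. \emph{J. Soviet Math.}, 9, 1978.

\bibitem{Szarek} S.~J. Szarek. On the best constants in the Khinchin inequality. \emph{Studia Math.}, 58, 1976.

\bibitem{Win} S.~Win. On a connection between the existence of $k$-trees and the toughness of a graph. \emph{Graphs Combin.}, 5, 1989.

\end{thebibliography}

\end{document}
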